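\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\bH{\mathbb{H}}
\newcommand\CC{\mathcal{C}}
\newcommand\FF{\mathcal{F}}
\newcommand\GG{\mathcal{G}}
\newcommand\KK{\mathcal{K}}
\newcommand\LL{\mathcal{L}}
\DeclareMathOperator\Homeo{Homeo}
\DeclareMathOperator\diam{diam}
\DeclarePairedDelimiter{\form}{\langle}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}

\begin{document}

\title{Critical regularity and rigidity of universal circle actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Groups acting on the circle, fibered $3$--manifold, Cannon--Thurston map, critical regularity, codimension one Anosov flow}

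\begin{abstract}
Let $T$ be a closed, orientable, fibered hyperbolic $3$--manifold. We show that the critical regularity of the universal circle action of $\pi_1(T)$ is exactly $3/2$, and that this action has only one $C^{3/2}$ model up to $C^{3/2}$ conjugacy. This follows from a classification: a closed hyperbolic $(n+1)$--manifold group, $n\ge2$, has no minimal locally discrete action on the circle in regularity above $1+1/n$, and in regularity $1+1/n$ such actions are exactly the invariant sphere-filling curves, parametrized by volume. We also prove that above regularity $3/2$, every finitely generated locally discrete group without an invariant probability measure has positive first $\ell^2$--Betti number. Finally, a codimension one Anosov flow in dimension $n+2\ge 4$ is orbit equivalent to a suspension as soon as its codimension one foliation is $C^{1+\alpha}$ for some $\alpha>1/n$. This improves theorems of Ghys and Simi\'c on Verjovsky's conjecture, and is optimal in dimension four.

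\smallskip
{\noindent\footnotesize \textbf{MSC\textup{2020}:} Primary 37C85. Secondary 37E10, 37D20, 57K32.}
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we determine how smooth the natural circle actions of hyperbolic $3$--manifold groups can be made. Let $S$ be a closed orientable surface of genus at least two, and let $T$ be the mapping torus of an orientation preserving pseudo-Anosov homeomorphism of $S$. Lifts of the monodromy extend to the circle at infinity of $\widetilde S$. Together with the deck transformations, they give the \emph{universal circle action}
\[\pi_1(T)=\pi_1(S)\rtimes\bZ\longrightarrow\Homeo_+(S^1).\]
By work of Miyoshi~\cite{Miyoshi}, which rests on Ghys' rigidity theorem for Fuchsian actions~\cite{Ghys93}, this action is not topologically conjugate to a $C^3$ action. Bonatti, Kim, Koberda and Triestino~\cite[Section 4]{BKKT} raised the problem of understanding its regularity, and asked in particular whether it is conjugate to a $C^1$ action.

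Two features of this action will matter to us. The first is that it has a Cannon--Thurston map~\cite{CT}. If $\Gamma$ is the fundamental group of a closed hyperbolic $(n+1)$--manifold, then a \emph{Cannon--Thurston map} for an action of $\Gamma$ on $S^1$ is a continuous equivariant map
\[f\colon S^1\to S^n=\partial\bH^{n+1}.\]
The second is local discreteness. A $C^1$ action on $S^1$ is \emph{locally discrete} if no sequence of nontrivial group elements converges to the identity in the $C^1$ topology on some interval. In particular, a locally discrete action is faithful.

\subsection{Main result}
For $0<\alpha\le1$, a diffeomorphism is $C^{1+\alpha}$ if its derivative is $\alpha$--H\"older. Our main theorem finds the highest regularity that a minimal locally discrete action of $\Gamma$ can have, and classifies the actions which have it.

\begin{thm}\label{thm:main}
Let $\Gamma$ be the fundamental group of a closed hyperbolic manifold of dimension $n+1\ge3$, and let $\rho\colon\Gamma\to\Homeo_+(S^1)$ be a minimal action.
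\begin{enumerate}
\item\label{m1} If $\alpha>1/n$, then $\rho$ is not topologically conjugate to a locally discrete $C^{1+\alpha}$ action.
\item\label{m2} The action $\rho$ is topologically conjugate to a locally discrete $C^{1+1/n}$ action if and only if it has a Cannon--Thurston map.
\item\label{m3} Suppose that $\rho$ has a Cannon--Thurston map. Then all $C^1$ actions which are topologically conjugate to $\rho$ are locally discrete. If two of them are $C^{1+1/n}$, then every topological conjugacy between the two is a $C^{1+1/n}$ diffeomorphism.
\end{enumerate}
\end{thm}

Thus, at the critical exponent, smoothness and discreteness alone force the circle to fill the sphere at infinity. The universal circle action is minimal because $\pi_1(S)$ already acts minimally, so the case $n=2$ gives the following.

\begin{cor}\label{cor:3M}
Let $T$ be as above. The universal circle action of $\pi_1(T)$ is topologically conjugate to a $C^{1+\alpha}$ action if and only if $\alpha\le1/2$. Its $C^{3/2}$ model is unique up to $C^{3/2}$ conjugacy.
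\end{cor}

The $C^{3/2}$ model remembers the hyperbolic metric of $T$. Indeed, equation~\eqref{eq:F} below shows that an element of translation length $\ell$ has derivative $e^{\pm2\ell}$ at each of its fixed points on the circle. Corollary~\ref{cor:3M} holds equally for the action on the boundary of the orbit space of any quasigeodesic pseudo-Anosov flow on a closed orientable hyperbolic $3$--manifold. These actions are minimal, and they have Cannon--Thurston maps by Frankel~\cite{Frankel} and Fenley~\cite{Fenley}; see~\cite[Section 5]{FMP}.

The existence statement in Corollary~\ref{cor:3M} is not new. Fenley, Mann and Potrie~\cite{FMP}, using an idea of Tholozan, smooth such actions by pulling back the area of $S^2$ to the circle. Calegari and Loukidou~\cite[Section 6]{CL} study the same parametrization, and show that in it the Cannon--Thurston map of a flow without perfect fits is $1/2$--H\"older. The ``if'' direction of Theorem~\ref{thm:main}\,\eqref{m2} is a small extension of these results. Our contributions are the matching obstruction, the converse and the rigidity.

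\subsection{Semidirect products and $\ell^2$--Betti numbers}
The obstruction comes from a fact about arbitrary finitely generated groups. The definition of $\ell^p$--cohomology is recalled in Subsection~\ref{ss:lp}.

\begin{thm}\label{thm:lp}
Let $G$ be a finitely generated group with a locally discrete $C^{1+\alpha}$ action on $S^1$ which preserves no probability measure. Then $\ell^pH^1(G)\ne0$ for all $p>1/\alpha$. In particular, if $\alpha>1/2$ then $b_1^{(2)}(G)>0$.
\end{thm}

The first $\ell^2$--Betti number vanishes for every semidirect product $H\rtimes\bZ$ with $H$ finitely generated~\cite{Gaboriau,Luck}, which is the class of groups studied in~\cite{BKKT}.

\begin{cor}\label{cor:semi}
Let $H$ be finitely generated and let $\alpha>1/2$. Then every locally discrete $C^{1+\alpha}$ action of $H\rtimes\bZ$ on $S^1$ preserves a probability measure.
\end{cor}

By Corollary~\ref{cor:3M}, both statements about $\alpha>1/2$ fail at $\alpha=1/2$. The same threshold occurs in Navas' theorem on Kazhdan groups acting on the circle~\cite{Navas}, whose proof uses a different cocycle.

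\subsection{Codimension one Anosov flows}
Verjovsky's conjecture predicted that in dimension at least four, every codimension one Anosov flow is orbit equivalent to a suspension. Ghys~\cite{Ghys88} proved this for volume preserving flows whose codimension one bundle is $C^2$, and Simi\'c~\cite{Simic} weakened the regularity assumption to $C^{1+\alpha}$ for \emph{every} $\alpha<1$. The conjecture was recently disproved in dimension four~\cite{FMP}. Our method locates the regularity at which it starts to hold there.

We call a codimension one foliation \emph{transversely $C^{1+\alpha}$} if it has an atlas of $C^1$ foliation charts whose transverse coordinate changes are $C^{1+\alpha}$. This is the case if its tangent bundle is $C^{1+\alpha}$.

\begin{thm}\label{thm:anosov}
Let $\phi^t$ be an Anosov flow on a closed connected manifold of dimension $n+2\ge4$, with one--dimensional strong unstable bundle. Suppose that the weak stable foliation is transversely $C^{1+\alpha}$ for some $\alpha>1/n$. Then $\phi^t$ is orbit equivalent to the suspension of a hyperbolic toral automorphism.
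\end{thm}

No invariant volume is assumed. The counterexamples of~\cite{FMP} are constructed so that their weak stable foliation is the suspension of a circle action with a Cannon--Thurston map, parametrized by area. This foliation is transversely $C^{3/2}$ by Lemma~\ref{l:ct}. So in dimension four, the inequality $\alpha>1/2$ cannot be relaxed.

\subsection{Ideas of the proofs}
We regard the distortion of $g$ on a fixed interval as a function of $g$, and truncate it. Local discreteness limits how tightly the undistorted images of the interval can be packed, and it follows that the truncated function has $p$--summable gradient for $p>1/\alpha$. A related use of local discreteness appears in Deroin's work on Poisson boundaries~\cite{Deroin}. Part~\eqref{m1} of Theorem~\ref{thm:main} then follows from Pansu's computation of the $L^p$--cohomology of hyperbolic space~\cite{Pansu}.

When $\alpha=1/n$, the same estimates show that a definite proportion of the group contracts length on $S^1$ and volume on $S^n$ at the same rate. An averaging construction in the style of Patterson and Sullivan~\cite{Sullivan} turns this into a measurable equivariant map from the circle to the light cone. We prove that this map is H\"older by zooming in at a density point, as in~\cite{SS}.

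For Theorem~\ref{thm:anosov}, topological dimension theory takes the place of Pansu's theorem. This step is inspired by the relation between $\ell^p$--cohomology and conformal dimension~\cite{BK}. The last step uses limiting local flows, as in~\cite{Rebelo}, and an argument of Plante~\cite{Plante}.

\section{Preliminaries}

We write $S^1=\bR/\bZ$, and all actions on $S^1$ preserve orientation. Intervals are compact and nondegenerate unless they are called open, and $|J|$ is the length of $J$. The letters $c$ and $C$ denote positive constants which may change from line to line, and $a\asymp b$ means $ca\le b\le Ca$. We usually omit the action from the notation, and write $Dg(x)$ for the derivative of $g$ at $x\in S^1$.

\subsection{Hyperbolic space}
Let $V=\bR^{n+2}$ carry the form $\form{v,v'}=v_0v'_0-\sum_{i\ge1}v_iv'_i$. We set
\[\KK=\{v\in V:\form{v,v}\ge0,\ v_0>0\}.\]
Inside $\KK$ lie the hyperboloid $\bH=\bH^{n+1}$, given by $\form{v,v}=1$, and the light cone $\CC$, given by $\form{v,v}=0$. The unit sphere $S^n$ is the set of rays of $\CC$, and $[v]\in S^n$ denotes the ray of $v$. We put $o=(1,0,\ldots,0)$, and for $v\in\KK$ we write $|v|=\form{v,o}$. An isometry $\gamma$ of $\bH$ acts conformally on $S^n$, with
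\[|\gamma'([v])|=\frac{|v|}{|\gamma v|},\qquad \|\gamma\xi-\gamma\eta\|^2=|\gamma'(\xi)|\,|\gamma'(\eta)|\,\|\xi-\eta\|^2.\]

Throughout, $\Gamma$ is as in Theorem~\ref{thm:main}. By the Borel density theorem, it acts irreducibly on $V$. For $g\in\Gamma$ we set
\[R(g)=d(o,go),\qquad a(g)=|go|^{-n}\asymp e^{-nR(g)}.\]
Comparing volumes, we have
\begin{equation}\label{eq:growth}
\#\{g\in\Gamma:R\le R(g)\le R+1\}\le Ce^{nR}.
\end{equation}
We will also use the following standard consequence of cocompactness.

\begin{lem}\label{l:zoom}
For every $\xi\in S^n$ and $0<r\le2$, there is an element $\gamma\in\Gamma$ such that $|\gamma'|\asymp1/r$ on the closed ball of radius $r$ about $\xi$. The constants depend only on $\Gamma$.
\end{lem}

Indeed, one takes $\gamma^{-1}o$ at bounded distance from the point of the ray $[o,\xi)$ whose distance from $o$ is $\log(2/r)$.

\subsection{The volume parametrization}
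The next lemma collects what we need about Cannon--Thurston maps. Much of it can be found in~\cite{FMP,CL}; we give a proof in the generality that we use.

\begin{lem}\label{l:ct}
Suppose that $\Gamma$ acts minimally on $S^1$, with a Cannon--Thurston map $f$.
\begin{enumerate}
\item\label{c1} The map $f$ is the only Cannon--Thurston map of the action.
\item\label{c2} No sequence in $\Gamma\setminus\{1\}$ converges to the identity uniformly on an interval.
\item\label{c3} There is a unique probability measure $\mu$ on $S^1$ such that
\begin{equation}\label{eq:conf}
\mu(\gamma E)=\int_E|\gamma'(f(x))|^n\,d\mu(x)
\end{equation}
for all $\gamma\in\Gamma$ and all Borel sets $E$.
\item\label{c4} The map $x\mapsto\mu([0,x])$ is a homeomorphism which conjugates the action to a $C^{1+1/n}$ action.
\end{enumerate}
\end{lem}

\begin{proof}
The image of $f$ is closed and invariant, so $f$ is onto. The set of points near which $f$ is constant is therefore a proper open invariant subset of $S^1$. It is empty by minimality.

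\eqref{c1} Let $f_1$ be another Cannon--Thurston map. The image of $(f,f_1)$ is a compact invariant subset of $S^n\times S^n$. It meets the diagonal, as one sees by applying to one of its points the powers of a suitable loxodromic element. So the closed invariant set $\{f=f_1\}$ is nonempty, and hence equals $S^1$.

\eqref{c2} If $g_k\to1$ uniformly on $J$, then $g_k\to1$ pointwise on the infinite set $f(J)$. Since $\Gamma$ acts freely and properly discontinuously on triples of distinct points of $S^n$, we have $g_k=1$ for large $k$.

\eqref{c3} We first bound the size of the fibers of $f$. Suppose that $k\ge2$ points of $f^{-1}(\xi)$ cut the circle into intervals $J_1,\ldots,J_k$. For small $r$, each $f(J_i)$ contains both $\xi$ and a point at distance $r$ from $\xi$. With $\gamma$ as in Lemma~\ref{l:zoom}, we get $\diam f(\gamma J_i)\ge c$. By uniform continuity of $f$, the lengths $|\gamma J_i|$ are bounded below, so $k$ is bounded above.

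Thus $E\mapsto\int_{S^n}\#(E\cap f^{-1}(\xi))\,d\xi$ is a finite nonzero Borel measure. It satisfies \eqref{eq:conf} by a change of variables.

Now let $\mu$ be any finite nonzero measure satisfying \eqref{eq:conf}. It has full support by minimality, and it has no atoms by Lemma~\ref{l:zoom}. Given an interval $J$, apply Lemma~\ref{l:zoom} with $\xi\in f(J)$ and $r=\diam f(J)$. As before $|\gamma J|$ is bounded below, so $\mu(\gamma J)\asymp1$. Then \eqref{eq:conf} gives
\begin{equation}\label{eq:diam}
\mu(J)\asymp(\diam f(J))^n,
\end{equation}
with constants depending on $\mu$. Hence any two such measures $\mu_1,\mu_2$ satisfy $\mu_1\ge c\mu_2$ for some $c>0$. Take the largest such $c$. The measure $\mu_1-c\mu_2$ again satisfies \eqref{eq:conf}, so it must be zero. This proves uniqueness.

\eqref{c4} The map is a homeomorphism since $\mu$ has full support and no atoms. In the new coordinate, $\mu$ is Lebesgue measure. So $f$ is $1/n$--H\"older by \eqref{eq:diam}, and $D\gamma=|\gamma'\circ f|^n$ by \eqref{eq:conf}.
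\end{proof}

\subsection{First $\ell^p$--cohomology}\label{ss:lp}
Let $G$ be a finitely generated group. A function $u\colon G\to\bR$ has \emph{finite $p$--energy} if
\[\sum_{g\in G}|u(sg)-u(g)|^p<\infty\quad\text{for every }s\in G.\]
The space $\ell^pH^1(G)$ is the quotient of the space of these functions by $\ell^p(G)+\bR$. In particular, a function of finite $p$--energy which has no limit at infinity represents a nonzero class. For nonamenable $G$, we have $\ell^2H^1(G)\ne0$ if and only if $b_1^{(2)}(G)>0$; see~\cite{BV}.

\section{Proof of Theorem~\ref{thm:main}}

\subsection{Distortion as a function on the group}\label{ss:dist}
In this subsection, $G$ is as in Theorem~\ref{thm:lp}. Given an interval $I$ and a $C^{1+\alpha}$ diffeomorphism $g$ defined on it, we set
\begin{equation}\label{eq:kappa}
\kappa(g)=\sup_{x\ne y\in I}\ \Bigl(\frac{|I|}{|x-y|}\Bigr)^{\alpha}\,\Bigl|\log\frac{Dg(x)}{Dg(y)}\Bigr|.
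\end{equation}
If $\kappa(g)<2$, then on $I$ we have
\begin{equation}\label{eq:bd}
e^{-2}\,|gI|/|I|\le|Dg|\le e^2\,|gI|/|I|.
\end{equation}

By the $C^1$ version of Sacksteder's theorem~\cite{DKN}, a finitely generated group of $C^1$ diffeomorphisms of $S^1$ with no invariant probability measure has an element with a hyperbolic fixed point. So there are $h\in G$ and $x_0\in S^1$ with $h(x_0)=x_0$ and $Dh(x_0)<1$. Fix $\theta\in(Dh(x_0),1)$, and let $I$ be a short interval centered at $x_0$ on which $Dh\le\theta$. The chain rule gives $\kappa(h^k)\le C|I|^\alpha\sum_{i\ge0}\theta^{i\alpha}$. We fix $I$ so short that
\begin{equation}\label{eq:h}
\kappa(h^k)\le1/2\quad\text{for all }k\ge0.
\end{equation}
For $t\in\{1,2\}$, we define
\[A_t=\{g\in G:\kappa(g)<t\},\qquad u_t(g)=\max(0,t-\kappa(g)),\qquad w_t(g)=|gI|\cdot1_{A_t}(g).\]

\begin{lem}\label{l:dist}
The following hold.
\begin{enumerate}
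\item\label{d1} For each $s\in G$, there is a constant $C_s$ such that for all $g\in G$ and $t\in\{1,2\}$,
\[|u_t(sg)-u_t(g)|\le C_s\bigl(w_t(g)^\alpha+w_t(sg)^\alpha\bigr).\]
\item\label{d2} There is a constant $C$ such that for all $r>0$ and $x\in S^1$,
\[\#\{g\in A_2:r\le|gI|\le2r,\ x\in gI\}\le C.\]
Consequently, at most $C/r$ elements $g\in A_2$ satisfy $r\le|gI|\le2r$.
\item\label{d3} The function $u_1$ has no limit at infinity.
\end{enumerate}
\end{lem}

\begin{proof}
\eqref{d1} Suppose $g\in A_2$. We have $\log D(sg)=\log Dg+(\log Ds)\circ g$, and $\kappa(g)$ is a seminorm of $\log Dg$. If $H_s$ is the H\"older constant of $\log Ds$, then \eqref{eq:bd} yields
\begin{equation}\label{eq:step}
|\kappa(sg)-\kappa(g)|\le H_s\,(e^2|gI|)^\alpha.
\end{equation}
This proves the claim if $g\in A_t$. If $sg\in A_t$, we argue with $s^{-1}$ instead. Otherwise both sides vanish.

\eqref{d2} For $g$ in the given set, consider the rescaled map $\hat g=(g-x)/r\colon I\to[-2,2]$. Its image has length between $1$ and $2$, and $\kappa(\hat g)\le2$. By the Arzel\`a--Ascoli theorem, the maps with these properties form a compact set of embeddings in the $C^1$ topology. So it suffices to show that the maps $\hat g$ are separated in this topology, uniformly in $x$ and $r$.

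If they are not, then there are pairs $g_k\ne g'_k$, rescaled using the same $x_k$ and $r_k$, for which $\hat g_k$ and $\hat g'_k$ converge to the same embedding. On the middle third of $I$, the nontrivial elements $g_k^{-1}g'_k=\hat g_k^{-1}\hat g'_k$ then converge to the identity in the $C^1$ topology. This contradicts local discreteness. The last assertion follows by integrating over $x$.

\eqref{d3} The element $h$ has infinite order, and $u_1(h^k)\ge1/2$ for $k\ge0$ by \eqref{eq:h}. On the other hand $h^{-k}I\supseteq I$, so part \eqref{d2} shows that $u_1(h^{-k})=0$ for large $k$.
\end{proof}

Summing part \eqref{d2} over dyadic values of $r$, we find that
\begin{equation}\label{eq:sum}
\sum_{g\in G}w_2(g)^q<\infty\quad\text{for all }q>1.
\end{equation}
In particular, $|gI|\to0$ as $g\to\infty$ in $A_2$, and for each $s$ we have $u_t(sg)-u_t(g)\to0$ as $g\to\infty$ in $G$.

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
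By Lemma~\ref{l:dist} and \eqref{eq:sum}, the function $u_1$ has finite $p$--energy for $p>1/\alpha$, and it has no limit at infinity. So $\ell^pH^1(G)\ne0$. The group $G$ is nonamenable because it preserves no probability measure, and the last assertion follows.
\end{proof}

\subsection{Comparing the circle with the sphere}
From now until Subsection~\ref{ss:finish}, we take $G=\Gamma$, acting minimally and locally discretely by $C^{1+\alpha}$ diffeomorphisms. A minimal action with an invariant probability measure is conjugate to an action by rotations. Our action is faithful and $\Gamma$ is nonabelian, so there is no such measure, and Subsection~\ref{ss:dist} applies.

The next lemma is a quantitative form of Pansu's vanishing theorem~\cite{Pansu}. Its proof follows the usual argument by radial limits, which goes back to Strichartz~\cite{Strichartz}.

\begin{lem}\label{l:pansu}
There are constants $c,C_0>0$ such that for all large $R$,
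\[\sum_{|R(g)-R|\le C_0}w_1(g)^\alpha\ge c\,e^{(n-1)R}.\]
Moreover, $\alpha\le1/n$.
\end{lem}

\begin{proof}
Choose a smooth function $\chi\ge0$ on $\bH$, with compact support $K$, such that $\sum_g\chi(gz)=1$ for all $z$. We put
\[U(z)=\sum_{g\in\Gamma}u_1(g)\chi(gz).\]
If $gz$ and $g'z$ both lie in $K$, then $g'g^{-1}$ lies in a fixed finite set. So Lemma~\ref{l:dist}\,\eqref{d1} gives
\[\|\nabla U(z)\|\le C\sum_{gz\in K}w_1(g)^\alpha,\]
and the sum has boundedly many terms. In particular, $U$ is Lipschitz. We also have $U(g^{-1}o)-u_1(g)\to0$ as $g\to\infty$, so $U$ has no limit at infinity.

Fix $p>1/\alpha$. Then $\nabla U\in L^p(\bH)$ by \eqref{eq:sum}. For $\xi\in S^n$, let $z_R(\xi)$ be the point of $[o,\xi)$ at distance $R$ from $o$, and let $U_R=U\circ z_R$. In polar coordinates, we see that the function $\varphi(r)=e^{nr/p}\|\partial_rU_r\|_{L^p(S^n)}$ belongs to $L^p([1,\infty))$. It follows that $U_R$ converges in $L^p(S^n)$ to a function $U_\infty$, and that
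\[e^{nR/p}\|U_R-U_\infty\|_{L^p(S^n)}\le\int_R^\infty e^{-n(r-R)/p}\varphi(r)\,dr.\]
By Young's inequality, the right side is in $L^p([1,\infty))$ as a function of $R$. If $U_\infty$ were equal to a constant $b$, we would get $U-b\in L^p(\bH)$. The Lipschitz function $U$ would then tend to $b$ at infinity. So $U_\infty$ is not constant.

By the Poincar\'e inequality on $S^n$, the $L^1$ norm of the gradient of $U_R$ is therefore bounded below for large $R$. For a suitable $C_0$, the set $g^{-1}K$ meets $z_R(S^n)$ only if $|R(g)-R|\le C_0$, and it does so in a set of visual measure at most $Ce^{-nR}$. Hence
\[c\le e^R\int_{S^n}\|\nabla U(z_R(\xi))\|\,d\xi\le Ce^{(1-n)R}\sum_{|R(g)-R|\le C_0}w_1(g)^\alpha.\]
This is the first assertion. By H\"older's inequality, \eqref{eq:growth} and \eqref{eq:sum}, the last sum is at most $Ce^{nR(1-1/p)}$. So $p\ge n$. Since $p>1/\alpha$ was arbitrary, we get $\alpha\le1/n$.
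\end{proof}

We now assume that $\alpha=1/n$. The group $\Gamma$ acts on the locally compact space $Y=S^1\times\KK$ by
\[\gamma\cdot(x,v)=\bigl(\gamma x,\ D\gamma(x)^{1/n}\,\gamma v\bigr).\]
We write
\[y_g=g\cdot(x_0,o)=(gx_0,v_g).\]
By \eqref{eq:bd}, every $g\in A_2$ satisfies
\begin{equation}\label{eq:v}
a(g)\,|v_g|^n=Dg(x_0)\asymp|gI|.
\end{equation}
Thus $|v_g|^n$ compares the contraction of $g$ on the circle with its typical contraction of volume on the sphere. For $L>1$, we consider the set of elements for which the two are comparable:
\[B_L=\{g\in A_2:1/L<|v_g|<L\}.\]

Let $\Gamma_N=\{g:R(g)\le N\}$, where $N\ge1$. If $g\in A_2\cap\Gamma_N$ and $|v_g|\ge1/L$, where $L\ge1$, then $|gI|\ge cL^{-n}e^{-nN}$. Applying Lemma~\ref{l:dist}\,\eqref{d2} at each dyadic scale above this one, we obtain
\begin{equation}\label{eq:mult}
\sum_{g\in A_2\cap\Gamma_N,\ |v_g|\ge1/L}1_{gI}\le C(N+\log L)\quad\text{on }S^1,
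\end{equation}
with $C$ independent of $N$ and $L$.

\begin{lem}\label{l:balanced}
There are $L_0>1$ and $c>0$ such that $\sum_{g\in A_1\cap B_{L_0}\cap\Gamma_N}a(g)\ge cN$ for all large $N$.
\end{lem}

\begin{proof}
For $g\in A_1$ we have $w_1(g)^{1/n}e^{-(n-1)R(g)}\asymp a(g)|v_g|$. Summing Lemma~\ref{l:pansu} over integers $R\le N-C_0$, we find a constant $c_1>0$ such that for large $N$,
\[\sum_{g\in A_1\cap\Gamma_N}a(g)|v_g|\ge c_1N.\]
By \eqref{eq:growth}, the terms with $|v_g|\le1/L$ contribute at most $CN/L$. The terms with $|v_g|\ge L$ contribute at most
\[L^{1-n}\sum_{g\in A_1\cap\Gamma_N,\ |v_g|\ge1}a(g)|v_g|^n\le CL^{1-n}N,\]
by \eqref{eq:v} and the integral of \eqref{eq:mult}. Since $n\ge2$, we may choose $L=L_0$ so that the remaining terms contribute at least $c_1N/2$. Each of them is at most $L_0\,a(g)$.
\end{proof}

\subsection{A map to the light cone}
Let $Z$ be the set of points $x\in S^1$ such that for some $L$, we have $x\in gI$ for infinitely many $g\in B_L$. On $S^1$, ``almost everywhere'' will refer to Lebesgue measure.

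\begin{lem}\label{l:meas}
There is a measurable map $F\colon S^1\to\CC\cup\{0\}$ which is nonzero on a subset of $Z$ of positive measure, and such that for all $\gamma\in\Gamma$ and almost all $x$,
\begin{equation}\label{eq:F}
F(\gamma x)=D\gamma(x)^{1/n}\,\gamma F(x).
\end{equation}
\end{lem}

\begin{proof}
Consider the measures
\[\sigma_N=\frac1N\sum_{g\in\Gamma_N}u_2(g)\,a(g)\,\delta_{y_g}\]
on $Y$. Their masses are bounded by \eqref{eq:growth}. We pass to a subsequence which converges, against compactly supported continuous functions, to a finite measure $\sigma$. Since $u_2\ge1$ on $A_1$, Lemma~\ref{l:balanced} shows that $\sigma$ gives positive mass to the compact set $\{1/L_0\le|v|\le L_0\}$. As $g\to\infty$ in $A_2$ we have $\form{v_g,v_g}=Dg(x_0)^{2/n}\to0$, so $\sigma$ is carried by $S^1\times\CC$.

\smallskip\noindent\emph{Step 1: quasi-invariance.} We claim that for $\gamma\in\Gamma$ and Borel functions $\varphi\ge0$ on $Y$,
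\begin{equation}\label{eq:qi}
\int\varphi(\gamma\cdot(x,v))\,\frac{|v|^n}{|\gamma v|^n}\,d\sigma=\int\varphi\,d\sigma.
\end{equation}
We may assume that $\varphi$ is continuous with compact support. Since $a(\gamma g)=a(g)|v_g|^n/|\gamma v_g|^n$, the left side for $\sigma_N$ equals
\[\frac1N\sum_{g\in\Gamma_N}u_2(g)\,a(\gamma g)\,\varphi(y_{\gamma g}).\]
Replacing $u_2(g)$ by $u_2(\gamma g)$ changes this by $o(1)$, because their difference tends to zero at infinity. Replacing the condition $g\in\Gamma_N$ by $\gamma g\in\Gamma_N$ changes it by $O(1/N)$, by \eqref{eq:growth}. The result is $\int\varphi\,d\sigma_N$, and the claim follows.

\smallskip\noindent\emph{Step 2: absolute continuity.} Let $\tau=|v|^n\sigma$. Fix $L>1$, and put
\[\psi_N=\frac1N\sum_{g\in B_L\cap\Gamma_N}1_{gI}.\]
By \eqref{eq:mult}, we have $\psi_N\le C$ for $N\ge\log L$. Also $\psi_N\to0$ pointwise outside $Z$. Let $\varphi\ge0$ be continuous on $S^1$. Using \eqref{eq:v}, and the fact that $|gI|\to0$ in $A_2$, we get
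\[\int_{1/L<|v|<L}\varphi(x)\,d\tau\le C\limsup_N\frac1N\sum_{g\in B_L\cap\Gamma_N}|gI|\,\varphi(gx_0)=C\limsup_N\int\varphi\,\psi_N\,dx\le C\int_Z\varphi\,dx.\]
The constants do not depend on $L$. So the projection of $\tau$ to $S^1$ is at most $C1_Z\,dx$. We may therefore disintegrate $\tau=\int\delta_x\otimes\tau_x\,dx$, where the $\tau_x$ are measures on $\CC$ of mass at most $C$, which vanish for $x\notin Z$. They are nonzero on a set of positive measure.

In terms of $\tau$, equation \eqref{eq:qi} reads $\int\varphi(\gamma\cdot(x,v))\,D\gamma(x)\,d\tau=\int\varphi\,d\tau$. By uniqueness of disintegration, we have
\begin{equation}\label{eq:tau}
\tau_{\gamma x}=\bigl(D\gamma(x)^{1/n}\gamma\bigr)_*\tau_x
\end{equation}
for all $\gamma$ and almost all $x$.

\smallskip\noindent\emph{Step 3: almost every $\tau_x$ is carried by one ray.} If $v,v'\in\CC$ are not proportional, then the ray through $v+v'$ meets $\bH$ in one point. Restrict $\tau_x\otimes\tau_x$ to such pairs, and let $\beta_x$ be its image in $\bH$. The measures $\beta_x$ have uniformly bounded mass, and $\beta_{\gamma x}=\gamma_*\beta_x$ by \eqref{eq:tau}.

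Let $\Omega\subseteq\bH$ be a ball, and put $b(x)=\beta_x(\Omega)$. The translates of $\Omega$ have bounded overlap, so $\sum_\gamma b(\gamma^{-1}x)$ is essentially bounded. By \eqref{eq:qi},
\[\infty>\int\sum_{\gamma\in\Gamma}b(\gamma^{-1}x)\,d\sigma=\int b(x)\sum_{\gamma\in\Gamma}|\gamma'([v])|^n\,d\sigma.\]
The last series diverges at every point of $S^n$, by Lemma~\ref{l:zoom}. So $b(x)=0$ for almost every $x$ with $\tau_x\ne0$. As $\Omega$ was arbitrary, $\beta_x=0$ almost everywhere, which proves Step 3.

\smallskip
When $\tau_x\ne0$, we let $F(x)$ be the median of $\tau_x$. That is, $F(x)$ is the first point $v$ of the ray such that the segment from $0$ to $v$ carries at least half of the mass. When $\tau_x=0$, we put $F(x)=0$. Then \eqref{eq:F} follows from \eqref{eq:tau}.
\end{proof}

\begin{prop}\label{p:holder}
The map $F$ agrees almost everywhere with a $1/n$--H\"older map $S^1\to\CC$, which satisfies \eqref{eq:F} everywhere.
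\end{prop}

\begin{proof}
Choose a point $x\in Z$ at which $F$ is nonzero and approximately continuous. There are $L>1$ and distinct elements $g_k\in B_L$ with $x\in g_kI$. The intervals $g_kI$ shrink to $x$, so by \eqref{eq:bd} the maps $F\circ g_k$ converge in measure on $I$ to the constant $F(x)$.

Put $\xi_k=Dg_k(x_0)^{1/n}g_k^{-1}o$. Pairing \eqref{eq:F} with $o$, we find that for almost every $y\in I$,
\[\form{F(g_ky),o}=\Bigl(\frac{Dg_k(y)}{Dg_k(x_0)}\Bigr)^{1/n}\form{F(y),\xi_k}.\]
We have $|\xi_k|=|v_{g_k}|\in(1/L,L)$ and $\kappa(g_k)<2$. After passing to a subsequence, $\xi_k$ converges to a vector $\xi\ne0$, and $\log(Dg_k/Dg_k(x_0))$ converges uniformly on $I$ to a $1/n$--H\"older function $q$. In the limit,
\begin{equation}\label{eq:coord}
\form{F(y),\xi}=|F(x)|\,e^{-q(y)/n}\quad\text{for almost every }y\in I.
\end{equation}

For $y\in S^1$, let $V_y$ be the set of vectors $\eta\in V$ such that $\form{F,\eta}$ agrees almost everywhere near $y$ with a $1/n$--H\"older function. This is a linear subspace, and by considering a basis we see that $V_y\subseteq V_{y'}$ for all $y'$ near $y$. Since $D\gamma$ is positive and $1/n$--H\"older, \eqref{eq:F} gives $V_{\gamma y}=\gamma V_y$. The set where $\dim V_y$ is maximal is thus open and invariant, so it is the whole circle. Hence $V_y$ is locally constant, and therefore constant. It is a $\Gamma$--invariant subspace, which is nonzero by \eqref{eq:coord}. By irreducibility, it equals $V$.

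So $F$ has a $1/n$--H\"older representative. By continuity, this representative takes values in $\CC\cup\{0\}$ and satisfies \eqref{eq:F} everywhere. Its zero set is a proper closed invariant set, and is therefore empty.
\end{proof}

\subsection{Finishing the proof}\label{ss:finish}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part \eqref{m1} is the last assertion of Lemma~\ref{l:pansu}.

If $\rho$ has a Cannon--Thurston map, then it is conjugate to a $C^{1+1/n}$ action by Lemma~\ref{l:ct}\,\eqref{c4}. All of its $C^1$ conjugates are locally discrete by Lemma~\ref{l:ct}\,\eqref{c2}. Conversely, given a minimal locally discrete $C^{1+1/n}$ action, let $F$ be as in Proposition~\ref{p:holder}. Then $f=[F]$ is a Cannon--Thurston map. This proves part \eqref{m2} and the first assertion of part \eqref{m3}.

With the same notation, \eqref{eq:F} gives
\[|F(\gamma x)|^{-n}\,D\gamma(x)=|\gamma F(x)|^{-n}=|\gamma'(f(x))|^n\,|F(x)|^{-n}.\]
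So the measure $|F|^{-n}dx$ satisfies \eqref{eq:conf}. In other words, in every $C^{1+1/n}$ model of $\rho$, the measure $\mu$ of Lemma~\ref{l:ct} has a positive $1/n$--H\"older density. By the uniqueness statements of that lemma, a topological conjugacy between two such models carries one of these measures to the other. It is therefore a $C^{1+1/n}$ diffeomorphism.
\end{proof}

\section{Proof of Theorem~\ref{thm:anosov}}

Let $M$ be the manifold and let $\FF$ be the weak stable foliation. We refer to~\cite{FH} for standard facts on Anosov flows. By Verjovsky's theorem~\cite{Verjovsky}, a codimension one Anosov flow in dimension at least four is transitive. Hence every leaf of $\FF$ is dense.

\subsection{Holonomy}
Fix a finite regular atlas of foliation charts $O_i$, with transverse coordinates $\pi_i\colon O_i\to X_i$ onto bounded open intervals. After shrinking the charts, we may assume that $\log|Ds|$ is bounded and uniformly $\alpha$--H\"older for each transverse coordinate change $s$. These changes generate the holonomy pseudogroup $\GG$ on $X=\bigsqcup X_i$.

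\begin{lem}\label{l:gap}
There is a constant $c_0>0$ with the following property. If $g\in\GG$ is defined on an open interval and has a fixed point $x$ with $\bigl|\log|Dg(x)|\bigr|<c_0$, then $g$ is the identity.
\end{lem}

\begin{proof}
The germ of $g$ at $x$ is the holonomy of a loop in a leaf. A leaf is either simply connected, or its fundamental group is generated by a periodic orbit. The derivative of the holonomy of a periodic orbit is its unstable multiplier, whose modulus is uniformly bounded away from $1$. So for suitable $c_0$, the loop is contractible and the germ is trivial. The set of points at which $g$ has trivial germ is open, and by what we just proved it is also closed.
\end{proof}

In the same way, two elements of $\GG$ defined on an open interval coincide if they have the same germ at one point. We call $\GG$ \emph{locally discrete} if there is no open interval on which a sequence of elements of $\GG$, all different from the identity, converges to the identity in the $C^1$ topology.

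There are only countably many periodic orbits, so we can fix a leaf $\LL$ of $\FF$ which contains none. If $W\subseteq\LL$ is a strong stable manifold, then $W\cong\bR^n$, and $(t,\xi)\mapsto\phi^t\xi$ is a diffeomorphism $\bR\times W\to\LL$.

We replace $\LL$ by a graph. Choose compact sets $K_i\subseteq O_i$ whose interiors cover $M$. A \emph{vertex} is a plaque $P\subseteq\LL$ of some $O_i$ which meets $K_i$, and we identify it with the point $\pi_i(P)\in X$. Vertices $P\subseteq O_i$ and $P'\subseteq O_{i'}$ are \emph{adjacent} if $P\cap K_i$ meets $P'\cap K_{i'}$. By compactness, there is a constant $\delta>0$ such that the corresponding coordinate change is always defined on the $\delta$--neighborhood of the vertex. The graph is countable and connected, has bounded valence, and is quasi-isometric to $\LL$.

Since $\LL$ is simply connected, there is exactly one germ $g_{xy}$ of $\GG$ taking a vertex $x$ to a vertex $y$. So there is a positive function $j$ on the vertices with
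\[|Dg_{xy}(x)|=j(y)/j(x).\]
Adjacent vertices have comparable values of $j$.

For $\xi\in W$ and $k\in\bZ$, choose $i$ with $\phi^{-k}\xi\in K_i$, and let $y_k(\xi)$ be the plaque of $O_i$ through this point. Consecutive vertices of this sequence are at bounded distance. The linear holonomy along an orbit is the action of $D\phi^t$ on $TM/T\FF$, which is uniformly expanding. Therefore
\begin{equation}\label{eq:hyp}
j(y_{k+m}(\xi))\le Ce^{-cm}\,j(y_k(\xi))\quad\text{for all }k\in\bZ,\ m\ge0.
\end{equation}

\subsection{The dimension argument}

\begin{prop}\label{p:nondiscrete}
The pseudogroup $\GG$ is not locally discrete.
\end{prop}

\begin{proof}
Suppose that it is. We use the distortion functions of Subsection~\ref{ss:dist}, now with one function for each vertex.

\smallskip\noindent\emph{Step 1: distortion along orbits.} Let $r>0$ be small. For a vertex $x$, put $I_x=[x-r,x+r]$. If $g_{xy}$ extends to an element of $\GG$ defined near $I_x$, then the extension is unique on $I_x$, and we let $\kappa_x(y)$ be its distortion \eqref{eq:kappa} on $I_x$. Otherwise we put $\kappa_x(y)=\infty$.

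Suppose $\kappa_x(y)<2$. By \eqref{eq:bd}, we have $|g_{xy}I_x|\asymp r\,j(y)/j(x)$. If this length is less than $\delta$, then we can compose with the coordinate change from $y$ to any adjacent vertex $y'$, and \eqref{eq:step} gives
\begin{equation}\label{eq:step2}
|\kappa_x(y')-\kappa_x(y)|\le C\bigl(r\,j(y)/j(x)\bigr)^\alpha.
\end{equation}
These constants do not depend on $r$. We claim that for $r$ small enough, the following holds.
\begin{itemize}
\item[$(*)$] Let $k\le l$ and $j(y_k(\xi))\le j(x)$. If one of the numbers $\kappa_x(y_k(\xi))$ and $\kappa_x(y_l(\xi))$ is less than $1$, then they differ by at most $1/2$.
\end{itemize}
Indeed, by \eqref{eq:hyp} the two vertices are joined by an edge path along which $\sum_y(j(y)/j(x))^\alpha\le C$. Starting from the appropriate end, we apply \eqref{eq:step2} edge by edge. As long as $\kappa_x<2$, the intervals have length at most $Cr$, and the total change is at most $Cr^\alpha$. So it suffices that $Cr<\delta$ and $Cr^\alpha\le1/2$. We now fix $r$.

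The proof of Lemma~\ref{l:dist}\,\eqref{d2} shows that for all vertices $x$ and all $\epsilon>0$,
\begin{equation}\label{eq:count}
\#\{y:\kappa_x(y)<2,\ \epsilon\le j(y)/j(x)\le2\epsilon\}\le C/\epsilon.
\end{equation}
The constant is independent of $x$. Indeed, the vertices lie in a compact subset of $X$, so in the argument by contradiction we may assume that the intervals $I_x$ converge.

\smallskip\noindent\emph{Step 2: boundary values.} Put $u_x=\max(0,1-\kappa_x)$. For all adjacent vertices $y,y'$ we have
\[|u_x(y)-u_x(y')|\le C\bigl(j(y)/j(x)\bigr)^\alpha.\]
To see this, we may assume $\kappa_x(y)<1$. The estimate follows from \eqref{eq:step2} if $|g_{xy}I_x|<\delta$, and from $0\le u_x\le1$ otherwise. By \eqref{eq:hyp}, the limit $\bar u_x(\xi)=\lim_{k\to\infty}u_x(y_k(\xi))$ exists for every $\xi\in W$, and
\begin{equation}\label{eq:tail}
|\bar u_x(\xi)-u_x(y_k(\xi))|\le C\bigl(j(y_k(\xi))/j(x)\bigr)^\alpha.
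\end{equation}
For any $k$, if $\eta$ is close enough to $\xi$ then $y_k(\eta)$ and $y_k(\xi)$ are at uniformly bounded distance. So $\bar u_x$ is continuous on $W$.

\smallskip\noindent\emph{Step 3: a continuum on which every $\bar u_x$ is constant.} Let $\Delta\subseteq W$ be a closed $n$--disk. For small $\epsilon>0$ and $\xi\in\Delta$, let $k\ge0$ be the first index with $j(y_k(\xi))\le\epsilon$. Then $j(y_k(\xi))\asymp\epsilon$, and $\kappa_{y_0(\xi)}(y_k(\xi))\le1/2$ by $(*)$. There are finitely many possibilities for $y_0(\xi)$. So by \eqref{eq:count}, at most $C/\epsilon$ vertices $y_k(\xi)$ arise in this way.

For a finite set $E$ of vertices, let $\Psi_E=(\bar u_x)_{x\in E}\colon\Delta\to\bR^E$. By \eqref{eq:tail}, its image is covered by $C/\epsilon$ balls of radius $C_E\,\epsilon^\alpha$. Thus $\Psi_E(\Delta)$ has Hausdorff dimension at most $1/\alpha<n$, and hence topological dimension at most $n-1$.

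Let $\Psi$ be the map on $\Delta$ whose coordinates are all the functions $\bar u_x$. The compact metrizable space $\Psi(\Delta)$ is the inverse limit of the spaces $\Psi_E(\Delta)$, so it also has dimension at most $n-1$. A continuous map between compact metrizable spaces whose fibers are totally disconnected cannot lower dimension~\cite[Chapter VI]{HW}. So some fiber of $\Psi$ contains a continuum $Q$ with more than one point.

\smallskip\noindent\emph{Step 4: the contradiction.} Fix $\xi\in Q$, let $m$ be large, and put $x=y_m(\xi)$. By $(*)$ we have $\bar u_x(\xi)\ge1/2$, so $\bar u_x\ge1/2$ on $Q$.

For $\eta\in Q$, let $k(\eta)$ be the least integer $k$ with $j(y_k(\eta))\le j(x)$, and put $y(\eta)=y_{k(\eta)}(\eta)$. Then $j(y(\eta))\asymp j(x)$. For large $l$ we have $\kappa_x(y_l(\eta))<1$, so $\kappa_x(y(\eta))<2$ by $(*)$. By \eqref{eq:count}, the function $\eta\mapsto y(\eta)$ takes a number of values which is bounded independently of $m$.

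As $m\to\infty$ we have $j(x)\to0$. For each $k_0$, the numbers $j(y_k(\eta))$ with $k\le k_0$ and $\eta\in\Delta$ are bounded below, by \eqref{eq:hyp}. Hence $k(\eta)\to\infty$ uniformly on $Q$. If $y(\eta)=y(\eta')$, then $\phi^{-k(\eta)}\eta$ and $\phi^{-k(\eta')}\eta'$ are joined by a path of bounded length in $\LL$. Projecting along orbits, we get a path of bounded length in $\phi^{-k(\eta)}W$. Its image under $\phi^{k(\eta)}$ joins $\eta$ to $\eta'$ and has length at most $Ce^{-ck(\eta)}$.

So $Q$ is covered by a bounded number of sets of arbitrarily small diameter. This is impossible, since $Q$ is infinite.
\end{proof}

\subsection{An affine structure}
A continuous nowhere vanishing vector field on an open interval is constant in a suitable $C^1$ coordinate, so it has a local flow by $C^1$ diffeomorphisms. We call such a field on an open subset of $X$ \emph{approximable} if each point of its domain has a neighborhood on which, for all small $t$, the time $t$ map is a $C^1$ limit of elements of $\GG$. The pseudogroup $\GG$ takes approximable fields to approximable fields.

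\begin{lem}\label{l:affine}
There is an approximable field near every point of $X$, and the ratio of any two approximable fields is locally constant.
\end{lem}

\begin{proof}
By Proposition~\ref{p:nondiscrete}, there are elements $g_k\in\GG$, different from the identity, which converge to it in the $C^1$ topology on an open interval $J$. The leaf of a periodic orbit is dense, so some $h\in\GG$ has a fixed point $x_0\in J$ with $Dh(x_0)=\lambda\in(0,1)$. As $h$ is $C^{1+\alpha}$, the maps $\lambda^{-m}(h^m-x_0)$ converge near $x_0$ to a $C^1$ coordinate which linearizes $h$. We may thus assume that $x_0=0$, that $[-1,1]\subseteq J$, and that $h(x)=\lambda x$ on $[-1,1]$.

By Lemma~\ref{l:gap}, we have $g_k(0)\ne0$ for large $k$. Given a small $\epsilon>0$, choose $m=m(k)\ge0$ with $\lambda\epsilon\le\lambda^{-m}|g_k(0)|\le\epsilon$. On $[-1/2,1/2]$, a subsequence of the maps
\[h^{-m}g_kh^m(x)=\lambda^{-m}g_k(\lambda^mx)\]
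converges in the $C^1$ topology to a translation, whose length lies in $[\lambda\epsilon,\epsilon]$. Taking powers and letting $\epsilon\to0$, we see that on $[-1/4,1/4]$ every translation of length at most $1/8$ is a $C^1$ limit of elements of $\GG$. So $\partial/\partial x$ is approximable near $0$. All orbits of $\GG$ are dense, and the first assertion follows.

Now take two approximable fields near a point. We choose a coordinate in which the first is $\partial/\partial x$, and let $\psi^t$ be the flow of the second. Fix a short interval $J'$ about the point. For small $t$, the map $\psi^t$ is $C^1$--close to the identity on $J'$. Suppose that $\psi^t(x)-x$ is not constant on $J'$, and let $b$ lie strictly between two of its values. The map $\psi^t-b$ is a $C^1$ limit of elements of $\GG$, and it moves some points of $J'$ to the left and others to the right. A close enough approximation is then different from the identity, and has a fixed point with derivative close to $1$. This contradicts Lemma~\ref{l:gap}. So $\psi^t$ is a translation on $J'$ for all small $t$, and the second field is constant there.
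\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:anosov}]
By Lemma~\ref{l:affine}, the foliation $\FF$ is transversely affine, and we conclude as in~\cite{Plante}. On the members of a finite open cover of $M$, approximable fields define continuous nowhere vanishing sections $\nu_i$ of $TM/T\FF$. These are invariant under local holonomy, and their ratios are locally constant. Using a partition of unity, choose smooth functions $b_i$ with $b_i-b_{i'}=\log|\nu_i/\nu_{i'}|$. The forms $db_i$ glue to a closed $1$--form $\beta$ on $M$, and $\|\nu_i\|=e^{b_i}$ defines a continuous norm on $TM/T\FF$.

The linear holonomy along a path in a leaf multiplies this norm by $\exp\int\beta$. Since the flow uniformly expands $TM/T\FF$, there is a time $t_0$ such that $\beta$ has integral at least $1$ over every orbit segment of duration $t_0$. By Schwartzman's criterion~\cite{Schwartzman}, a flow admitting such a closed form has a global cross section, which we may take to be connected. The return map is a codimension one Anosov diffeomorphism. By the theorem of Franks and Newhouse~\cite{Franks,Newhouse}, it is topologically conjugate to a hyperbolic toral automorphism.
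\end{proof}

\section{Other monodromies and questions}

\subsection{Punctured fibers and reducible monodromies}
The obstruction in Corollary~\ref{cor:3M} does not need the mapping torus to be closed or hyperbolic. The following applies, for instance, to the figure eight knot group.

\begin{prop}\label{p:general}
Let $S$ be an orientable hyperbolic surface of finite area, and let $\psi$ be an orientation preserving mapping class of $S$ of infinite order. Then for $\alpha>1/2$, the action of $\pi_1(S)\rtimes_\psi\bZ$ on $\partial\bH^2$ is not topologically conjugate to a $C^{1+\alpha}$ action.
\end{prop}

\begin{proof}
The action preserves no probability measure. By Corollary~\ref{cor:semi}, it suffices to show that if $g_k$ converges to the identity uniformly on an open interval $J$, then $g_k=1$ for large $k$.

Let $s\in\pi_1(S)$ satisfy $sJ\cap J\ne\varnothing$. The elements $g_ksg_k^{-1}\in\pi_1(S)$ converge to $s$ on some interval. Since $\pi_1(S)$ is Fuchsian, they equal $s$ for large $k$. The translates of $J$ under $\pi_1(S)$ cover the circle, which is connected, so such elements $s$ generate $\pi_1(S)$. Finitely many of them suffice. Thus $g_k$ centralizes $\pi_1(S)$ for large $k$. This centralizer is trivial, because $\psi$ has infinite order and $\pi_1(S)$ has trivial center.
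\end{proof}

\subsection{Questions}
Our analysis of the critical exponent uses cocompactness several times.

\begin{que}
Suppose that $S$ has punctures and $\psi$ is pseudo-Anosov. Is the action in Proposition~\ref{p:general} conjugate to a $C^{1+\alpha}$ action for every $\alpha<1/2$? What happens at $\alpha=1/2$?
\end{que}

No action with a Cannon--Thurston map seems to be known when $n\ge3$; see~\cite{FMP}. By Theorem~\ref{thm:main}, finding a minimal one is equivalent to a problem about diffeomorphisms.

\begin{que}
Is there a closed hyperbolic $(n+1)$--manifold, with $n\ge3$, whose fundamental group has a minimal locally discrete $C^{1+1/n}$ action on the circle?
\end{que}

Finally, the number $n$ in Theorem~\ref{thm:main} is the conformal dimension of $\partial\Gamma$.

\begin{que}
Let $G$ be a one--ended hyperbolic group acting minimally on $S^1$, with a continuous equivariant map $S^1\to\partial G$. Is the critical regularity of this action equal to $1+1/Q$, where $Q$ is the Ahlfors regular conformal dimension of $\partial G$, whenever $Q>1$?
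\end{que}

\end{document}
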